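\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\poly}{poly}

\title{Algebraic Invariants for Linear Hybrid Automata:\\ Recursion and Optimal Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the strongest algebraic invariant of an unguarded linear hybrid automaton can be computed in doubly exponential time, and that it remains computable, in triply exponential time, when the automaton may make recursive calls. Both bounds are optimal, and deciding whether the invariant excludes a given set of states is respectively coNEXPTIME-complete and co-2NEXPTIME-complete. Even without continuous dynamics, no elementary bound was known in the first case and computability was open in the second. The proofs rest on a pumping theorem for the Zariski closure of the set generated by finitely many multilinear maps.
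\end{abstract}

\section{Introduction}

To prove that a system never enters a bad state, one usually exhibits an invariant: a set that contains all reachable states, contains no bad one, and is simple enough to reason about. The search for invariants can be fully automated when the chosen class of sets has a computable \emph{strongest} member. For any such class one would like to know which systems have computable strongest invariants, and what the computation costs.

This paper addresses both questions for \emph{algebraic invariants} of \emph{unguarded linear hybrid automata}. Such an automaton has finitely many locations and real variables. The variables follow a linear differential equation within each location and undergo a linear update along each edge, and any edge may be taken at any time. A \emph{recursive} automaton may in addition call procedures, with parameters, local variables and return values. An algebraic invariant is one given by polynomial equations at each location. The strongest is the Zariski closure of the set of reachable states.

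Rodr\'iguez-Carbonell and Tiwari~\cite{RT05} computed this closure for a single linear differential equation. Derksen, Jeandel and Koiran~\cite{DJK05} computed the closure of a finitely generated matrix group, and Hrushovski, Ouaknine, Pouly and Worrell~\cite{HOPW23} that of a finitely generated matrix monoid, which settles the case of affine programs. Building on the latter result, Majumdar, Ouaknine, Pouly and Worrell~\cite{MOPW20} proved computability for all non-recursive linear hybrid automata. Complexity bounds have been obtained only in special cases. A loop with a single update can be handled in polynomial space~\cite{AKSV25}, and for groups Nosan et al.~\cite{NPSSW22} give a tenfold exponential bound. For monoids, Ait El Manssour et al.~\cite[Sec.~8]{AGLSW26} note that no elementary bound is known.

For recursive affine programs, M\"uller-Olm and Seidl~\cite{MS04} compute the invariants of any prescribed degree. Computing all of them amounts to computing the closure of a context-free set of matrices, and has remained open; see~\cite[Sec.~8]{MPS06} and~\cite{ANSW26}. The closest result is due to Ait El Manssour, Naraghi, Shirmohammadi and Worrell~\cite{ANSW26}, who solve the problem for one-counter languages and show that it is unsolvable for indexed languages.

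\medskip
\textbf{Main results.}
\textbf{First,} we compute the strongest algebraic invariant of a linear hybrid automaton in doubly exponential time. The same bound holds for the closure of a finitely generated matrix monoid, and for groups a single exponential suffices.
\textbf{Second,} we compute the strongest algebraic invariant of a recursive linear hybrid automaton in triply exponential time. In particular, the closure of a context-free set of matrices is computable.
\textbf{Third,} we show that both bounds for automata are optimal, up to the polynomial in the top exponent, and that the associated safety problems are complete for coNEXPTIME and co-2NEXPTIME.

All the upper bounds come from one structural result, stated in Section~\ref{sec:patterns}: the closure is covered by the closures of \emph{patterns} of bounded size, a pattern being an execution in which certain pieces may be repeated at will. In Section~\ref{sec:iteration} we prove this in the absence of recursion, by induction on rank. The reduction from monoids to groups follows~\cite{HOPW23} and its quantitative versions for finite monoids and finite quotients~\cite{BHKST20,AGLSW26,GLSW26}. The new point is that an infinite group increases the size of patterns only by a factor that is independent of the number and the height of its generators, so that the losses at different ranks merely multiply.

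In Section~\ref{sec:recursion} we treat recursion. We build an increasing sequence of monoids of calling contexts, in the spirit of Newton iteration~\cite{EKL10}. At some stage of bounded index, every long branch of a call tree has a segment that can be simulated, up to Zariski closure, by the contexts already built. Section~\ref{sec:algorithm} turns the structural result into algorithms, and Section~\ref{sec:lower} gives the lower bounds.

\section{Examples}

\subsection{Amplified oscillator}

Consider a procedure with global variables $x,v,z$, initially $1,0,1$. It lets the oscillator $\dot x=v$, $\dot v=-x$, $\dot z=0$ run for an arbitrary time. It then either returns at once, or doubles $x$ and $v$, calls itself, multiplies $z$ by $4$, and returns. The possible states when the outermost call returns form the circles $x^2+v^2=z=4^j$, $j\geq0$. The strongest algebraic invariant at that point is therefore the paraboloid $x^2+v^2=z$. If calls and returns are treated as ordinary edges, then $x^2+v^2$ and $z$ become independent powers of $4$ and no polynomial relation survives.

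\subsection{Binary counter}\label{sec:counter}

An automaton without guards can still count. Let a pair of variables $(x,y)$ represent the bit $0$ by $(1,0)$ and the bit $1$ by $(0,1)$, and call the pair \emph{dead} if it is $(0,0)$. The linear updates
\[ (x,y):=(0,x),\qquad (x,y):=(y,0),\qquad (x,y):=(0,y) \]
respectively change $0$ to $1$, change $1$ to $0$, and keep $1$. Each of them kills a pair holding the other bit, and dead pairs stay dead. On a counter made of $k$ pairs, let \textsf{inc} choose a position $j$, change bit $j$ from $0$ to $1$, and change all lower bits from $1$ to $0$. Define \textsf{dec} symmetrically, and let \textsf{max} apply the third update to every pair. Along runs that kill no pair, these are exactly increment, decrement, and a test for the value $2^k-1$.

Let $\mathcal U$ be a finite set of affine maps on further variables $z$, made linear with the help of a variable that is constantly $1$. Let \textsf{step} apply an arbitrary member of $\mathcal U$. Start with the counter at $0$ and with $z=z_0$, and consider two automata.
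\begin{itemize}
\item $\mathcal A_k$ repeats $(\textsf{inc};\textsf{step})$ at a single location $q$. Put $\tau=2^k-1$ and call the counter value $2^k-1$ \emph{final}.
\item $\mathcal A'_k$ calls the following procedure once and then stops at a location $q$:
\[ \mathsf{P}\;::=\;(\textsf{max};\ \textsf{step})\quad\text{or}\quad(\textsf{inc};\ \text{call }\mathsf P;\ \text{call }\mathsf P;\ \textsf{dec}). \]
By downward induction on $i$, a complete run of $\mathsf P$ that starts with counter value $i$ and kills no pair ends with value $i$ and executes \textsf{step} exactly $2^{2^k-1-i}$ times. Put $\tau=2^{2^k-1}$ and call the counter value $0$ \emph{final}.
\end{itemize}
In both cases, the values of $z$ reachable at $q$ with the final counter value form the finite set $\mathcal U^\tau(z_0)$. The counter variables only take the values $0$ and $1$, so the Zariski closure can be taken separately for each assignment to them. Hence \emph{the fibre of the strongest invariant over the final counter value is exactly $\mathcal U^\tau(z_0)$}. For $\mathcal U=\{z\mapsto 2z-1,\ z\mapsto 2z\}$ and $z_0=1$, this fibre is $\{1,\ldots,2^\tau\}$.

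\section{Mathematical Background}\label{sec:background}

We write $\poly$ for an absolute, effective polynomial, which may change from one occurrence to the next.

\paragraph{Varieties.}
Unless stated otherwise, topological notions refer to the complex Zariski topology, and $\cl X$ is the closure of $X$ in the ambient affine space. The real Zariski closure of $X\subseteq\R^d$ is $\cl X\cap\R^d$. The \emph{degree} of a variety is the sum of the degrees of its irreducible components. For varieties $X$ and $Y$ we have the following~\cite{Heintz83}.
\begin{itemize}
\item[(D1)] Both $X\cap Y$ and $X\times Y$ have degree at most $\deg X\cdot\deg Y$.
\item[(D2)] If $f:X\to\C^k$ is given by polynomials of degree at most $e\geq1$, then $\deg\cl{f(X)}\leq e^k\deg X$.
\item[(D3)] $X$ is the zero set of finitely many polynomials of degree at most $\deg X$.
\end{itemize}

\paragraph{Algebraic groups.}
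Let $G\leq\GL_r(\C)$ be a closed subgroup, with identity component $G^\circ$. Every nonempty closed subsemigroup of $G$ is a subgroup. If $G$ is connected, then the kernel of its adjoint representation is its centre, and $G$ is trivial if it has finite exponent~\cite{Humphreys}. There is always a finite subgroup $F$ with $G=FG^\circ$~\cite[Lemme~5.11]{BS64}. By the Jordan--Schur theorem, $F$ has an abelian subgroup of index at most $(\sqrt{8r}+1)^{2r^2}$~\cite[\S36]{CR62}.

\paragraph{Stable matrices.}
Let $\M=\C^{m\times m}$. For $x\in\M$, let $H(x)$ be the set of matrices with the same image and kernel as $x$. We call $x$ \emph{stable} if $\rk x^2=\rk x$. In that case $H(x)$ is an algebraic group isomorphic to $\GL(\im x)$, and inverses are taken in this group. It is the open subset of the linear space $x\M x$ formed by the matrices of rank $\rk x$. We use three facts about rank.
\begin{itemize}
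\item[(R1)] If $\rk ab=\rk b=\rk bc$, then $\rk abc=\rk b$.
\item[(R2)] If $b_1,\ldots,b_k$ have rank at most $r$ and $b_1\cdots b_k$ has rank $r$, then each factor $b_i\cdots b_j$ has rank $r$, image $\im b_i$ and kernel $\ker b_j$. It is stable if and only if $\rk b_jb_i=r$.
\item[(R3)] If $x$ is stable, $abc\in H(x)$ and $\rk b=\rk x$, then $b=bc\,(abc)^{-1}ab$.
\end{itemize}
The first two are immediate. For the third, the difference $w$ of the two sides satisfies $awc=0$. As $a$ is injective on $\im b\supseteq\im w$, we get $wc=0$. So $w$ vanishes on $\im c+\ker b=\C^m$.

Let $g$ be stable, with distinct nonzero eigenvalues $\lambda_1,\ldots,\lambda_k$, corresponding spectral projections $E_1,\ldots,E_k$, and unipotent part $g_u$. Let $\Lambda=\{a\in\Z^k:\lambda^a=1\}$. The closed subgroup of $H(g)$ generated by $g$ is~\cite{DJK05}
\begin{equation}\label{eq:cyclic}
\Big\{\Big(\sum_i z_iE_i\Big)\exp(t\log g_u)\;:\;t\in\C,\ z\in(\C^*)^k,\ z^a=1\text{ for all }a\in\Lambda\Big\}.
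\end{equation}
We call $g$ \emph{pumpable} if the group $\langle\lambda_1,\ldots,\lambda_k\rangle\cong\Z^k/\Lambda$ is torsion-free. Then~\eqref{eq:cyclic} is connected, so $\cl{\{g^j:j\geq1\}}$ is irreducible, and it contains $g^j$ for all $j\in\Z$. If the $\lambda_i$ lie in a number field of degree $D$ and have logarithmic height at most $h\geq1$, then $\Lambda$ has a basis with entries bounded by $(2kDh)^{O(k)}$, by a theorem of Masser~\cite{Masser88}.

\paragraph{Real algebra.}
Consider first-order formulas over the ordered field $\R$ with integer coefficients, $k$ variables, a bounded number of quantifier alternations, and length $s$, exponents being written in unary. In time $s^{\poly(k)}$ one can eliminate the quantifiers, decide satisfiability, find an algebraic satisfying point, and compute quantifier-free descriptions of the Euclidean connected components of the set defined~\cite[Chs.~13, 14 and~16]{BPR06}.

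\section{Algebraic Invariants for Recursive Hybrid Automata}\label{sec:automata}

As in~\cite{MOPW20}, a \emph{linear hybrid automaton} of dimension $d$ has a finite set $Q$ of locations and finitely many edges $(p,B,q)$, where $p,q\in Q$ and $B\in\R^{d\times d}$. Each location $q$ carries a differential equation $x'=A_qx$ and a real algebraic set $T_q\subseteq\R^d$ of initial states. It is an \emph{affine program} if every $A_q$ is zero.

A \emph{recursive} linear hybrid automaton also has finitely many \emph{call edges} $(p,s,t,q;B,C,D)$, where $p,s,t,q\in Q$ and $B,C,D\in\R^{d\times d}$. From state $x$ at $p$, such an edge starts a new run at $s$ in state $Dx$. When that run is at $t$ in some state $y$ it may return, and the caller then resumes at $q$ in state $Bx+Cy$. Thus $D$ passes parameters, $B$ retains local variables and $C$ collects results. All variables are global when $B=0$ and $C=D=I$.

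All matrix entries, and the coefficients of the equations of the $T_q$, are algebraic numbers, each given by its minimal polynomial and an isolating interval. We write $n$ for the total bit size of the input.

Every run acts on the state by a matrix. Let $\mathcal M_{o,q}$ collect the matrices of the runs from $o$ to $q$ in which all calls have returned, and $\mathcal R_{o,q}$ those in which calls may be pending. Formally, these are the least sets such that, for $\mathcal X\in\{\mathcal M,\mathcal R\}$ and all $o,q\in Q$,
\begin{equation}\label{eq:rules}
\begin{array}{rcll}
\mathcal X_{o,o}&\ni&I,\\
\mathcal X_{o,q}&\supseteq&e^{A_q\theta}\mathcal X_{o,q}&\text{for all real }\theta\geq0,\\
\mathcal X_{o,q}&\supseteq&B\mathcal X_{o,p}&\text{for each edge }(p,B,q),\\
\mathcal X_{o,q}&\supseteq&(B+C\mathcal M_{s,t}D)\,\mathcal X_{o,p}&\text{for each call edge }(p,s,t,q;B,C,D),\\
\mathcal R_{o,s}&\supseteq&D\mathcal R_{o,p}&\text{for each call edge }(p,s,t,q;B,C,D).
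\end{array}
\end{equation}
The set of states reachable at $q$ is $S_q=\bigcup_{o}\mathcal R_{o,q}T_o$, and the \emph{strongest algebraic invariant} is the family of sets $V_q=\cl{S_q}\cap\R^d$. Without call edges, $S_q$ is the collecting semantics of~\cite{MOPW20}, whose main theorem is the following.

\begin{theorem}[\cite{MOPW20}]
The family $\{V_q:q\in Q\}$ is computable for linear hybrid automata.
\end{theorem}

Our main theorem allows recursion and bounds the cost in both cases. Each $V_q$ is output as a disjunction of polynomial equations with real algebraic coefficients.

\begin{theorem}\label{thm:main}
The family $\{V_q:q\in Q\}$ can be computed
\begin{itemize}
\item[(a)] in time $2^{2^{\poly(n)}}$ for linear hybrid automata;
\item[(b)] in time $2^{2^{2^{\poly(n)}}}$ for recursive linear hybrid automata.
\end{itemize}
In each case the degree of $\cl{S_q}$ obeys the same bound.
\end{theorem}

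Theorem~\ref{thm:size} shows that the output can be this large. For verification one need not write it down. The \emph{separation problem} asks, given an automaton, a location $q$ and a set $\mathit{Bad}\subseteq\R^d$ defined by a quantifier-free formula, whether $V_q\cap\mathit{Bad}=\emptyset$. In other words, it asks whether some algebraic invariant proves that $\mathit{Bad}$ is unreachable at $q$.

\begin{theorem}\label{thm:separation}
The separation problem is coNEXPTIME-complete for linear hybrid automata and co-2NEXPTIME-complete for recursive linear hybrid automata. Hardness holds with integer coefficients, no continuous dynamics, one initial state and one bad state.
\end{theorem}

\section{Multilinear Systems and Patterns}\label{sec:patterns}

Fix $m\geq2$ and a number field $K\subseteq\C$ of degree $\delta$. A \emph{multilinear system} is a finite set of \emph{operations} on $\C^m$ with coefficients in $K$, each a constant, a linear map or a bilinear map. We assume that the identity map is among them. A \emph{term} is a finite tree built from the operations; its value is a vector. A \emph{context} is such a tree with at least one operation and with a hole in place of exactly one leaf; its value is a matrix in $\M$. The \emph{size} of a term or context is its number of operations. Contexts are multiplied by substitution into the hole, and we often identify them with their values.

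A \emph{pump} is a new unary symbol $v^+$, where $v$ is a context with pumpable value. \emph{Term patterns} and \emph{context patterns} are built like terms and contexts, from operations and pumps. In the size $|P|$ of a pattern, a pump $v^+$ counts for $|v|$. An \emph{instance} of $P$ is obtained by replacing each occurrence of a pump $v^+$, independently, by a power $v^j$ with $j\geq1$. We write $[P]$ for the closure of the set of values of instances of $P$.

The value of an instance is a multilinear function of the matrices $v^j$. Since each $[v^+]$ is irreducible, \emph{$[P]$ is irreducible}. For context patterns we have $[PP']=\cl{[P][P']}$. There are finitely many patterns of each size.

Call a quantity \emph{small} if it depends only on $m$ and $\delta$ and is at most $(2\delta)^{\poly(m)}$.

\begin{theorem}\label{thm:pumping}
There is a small $\gamma$ such that, in every multilinear system, the closure of the set of values of terms is the union of the sets $[P]$ over all term patterns $P$ of size at most $2^\gamma$. If there are no bilinear operations, then size at most $\gamma$ suffices.
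\end{theorem}

The proof occupies Sections~\ref{sec:iteration} and~\ref{sec:recursion}. It uses the small quantities
\[ \mu=\binom{m^2+3m}{3m},\qquad N=2(m!\,\delta)^2,\qquad J=\big\lceil(\sqrt{8m}+1)^{2m^2}\big\rceil N^m, \]
and three lemmas. The first is the usual stabilisation argument behind algorithms for invariants of bounded degree, and is valid in every dimension $m$.

\begin{lemma}\label{lem:witness}
Let $\Sigma\subseteq\M$. If a polynomial of degree at most $\Delta$ is nonzero at some nonempty product of elements of $\Sigma$, then it is nonzero at such a product of length at most $\binom{m^2+\Delta}{\Delta}$. Consequently, if $P$ is a context pattern and a polynomial of degree at most $3m$ does not vanish on $[P]$, then it is nonzero at an instance of $P$ of size at most $\mu|P|$.
\end{lemma}
\begin{proof}
Let $I_k$ be the space of polynomials of degree at most $\Delta$ that vanish on all products of length $1,\ldots,k$. Then $I_{k+1}$ consists of those $f\in I_1$ such that $X\mapsto f(sX)$ lies in $I_k$ for all $s\in\Sigma$. So the chain $I_0\supseteq I_1\supseteq\cdots$ is constant from its first repetition on, and $\dim I_0=\binom{m^2+\Delta}{\Delta}$. For the second claim, take an instance at which the polynomial is nonzero, and apply the first claim with $\Sigma=\{v\}$ to one pump after another.
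\end{proof}

The second is a variant of the exterior-algebra argument in~\cite{HOPW23}.

\begin{lemma}\label{lem:triangle}
Let $r\geq1$ and $a_1,c_1,\ldots,a_k,c_k\in\M$. If $\rk a_sc_s\geq r$ for all $s$, and $\rk a_sc_t<r$ whenever $s>t$, then $k\leq\mu$.
\end{lemma}
\begin{proof}
Let $f_s(X)$ be an $r\times r$ minor of $a_sX$ with $f_s(c_s)\neq0$. Since $f_s(c_t)=0$ for $t<s$, the $f_s$ are linearly independent polynomials of degree at most $m$.
\end{proof}

The third is the only place in the proof where the field $K$ matters.

\begin{lemma}\label{lem:components}
If $g\in K^{m\times m}$ is stable, then $g^\nu$ is pumpable for some $1\leq\nu\leq N$. If $x$ is stable and $G$ is a closed subgroup of $H(x)$ in which the matrices over $K$ are dense, then $[G:G^\circ]\leq J$.
\end{lemma}
\begin{proof}
The eigenvalues of $g$ lie in a field of degree at most $m!\,\delta$. The torsion subgroup of the group generated by the nonzero ones is cyclic, say of order $\nu$, and $g^\nu$ is pumpable. Euler's function satisfies $\sqrt{\nu/2}\leq\varphi(\nu)\leq m!\,\delta$, so $\nu\leq N$.

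Each coset of $G^\circ$ contains a matrix $g$ over $K$, and $g^\nu\in G^\circ$ because it generates a connected group. So all elements of $G/G^\circ$ have order at most $N$. Write $G=FG^\circ$ with $F$ finite, and take the abelian subgroup of $F$ given by the Jordan--Schur theorem. It is diagonalisable, hence generated by at most $m$ elements, so its image in $G/G^\circ$ has order at most $N^m$.
\end{proof}

\section{Reducing Iteration to Short Patterns}\label{sec:iteration}

All patterns in this section are context patterns. Let $W_\ell$ be the union of the sets $[P]$ with $|P|\leq\ell$. We show that the semigroup generated by $W_\ell$ lies in $W_{\gamma_3\ell}$ for a small $\gamma_3$.

Fix a closed subsemigroup $\Omega\subseteq\M$, and call $P$ \emph{admissible} if $[P]\subseteq\Omega$. Products and instances of admissible patterns are admissible. A matrix is \emph{$\ell$-covered} if it lies in $[P]$ for an admissible $P$ of size at most $\ell$, and a set is $\ell$-covered if all its elements are. The closure of an $\ell$-covered set is $\ell$-covered, and an irreducible $\ell$-covered set lies in a single such $[P]$.

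We begin with groups. As in~\cite{DJK05}, the identity component is assembled from cyclic groups and conjugates. We have to show that short words are enough for this.

\begin{lemma}\label{lem:group}
There is a small $\gamma_1$ with the following property. Let $x$ be stable and $H=H(x)$. Let $\mathcal P$ be a nonempty set of admissible patterns $P$ of size at most $\ell$, each satisfying $[P]\subseteq x\M x$ and $[P]\cap H\neq\emptyset$. Then the smallest closed subgroup $G\leq H$ containing all the sets $[P]\cap H$ is $\gamma_1\ell$-covered.
\end{lemma}
\begin{proof}
Let $e$ be the identity of $H$. Since $\Omega\cap H$ is a closed subgroup of $H$, we have $\cl G\subseteq\Omega$. The values of instances that lie in $H$ generate a dense subsemigroup of $G$, so $[G:G^\circ]\leq J$ by Lemma~\ref{lem:components}.

By Lemma~\ref{lem:witness}, applied to a minor, each $P\in\mathcal P$ has an instance $g_P\in H$ of size at most $\mu\ell$. A \emph{word} is a nonempty product of the $g_P$. Choose $\nu\leq N$ with $g_P^\nu$ pumpable, and let $g_P^-$ be the pattern $g_P^{\nu-1}(g_P^\nu)^+$. It has size at most $2N\mu\ell$, and $g_P^{-1}\in[g_P^-]\subseteq\cl G$. Put
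\[ \kappa=2J+\binom{m^4+N^2}{N^2},\qquad s_i=2(m^2+1)^iN\kappa\mu\ell. \]
Note that $\kappa\leq2J+(N^2+1)^{m^4}$ is small.

\emph{Step 1: a connected normal subgroup.}
Call a pattern $R$ \emph{inner} if $e\in[R]\subseteq\cl G$. The patterns $Pg_P^-$ are inner and have size at most $s_0$. Let $U_i$ be the smallest closed subgroup containing $[R]\cap H$ for all inner $R$ of size at most $s_i$. These generating sets are irreducible and contain $e$. Start from $\{e\}$ and, for as long as this enlarges the current set, multiply it on the right by a generating set and take the closure in $H$. Each step raises the dimension, so there are at most $m^2$ steps. The final set is a closed semigroup containing the generating sets, so it is $U_i$. Hence $U_i$ is connected, and $U_i=[R_i]\cap H$ for an inner pattern $R_i$ of size at most $m^2s_i$. (If $U_i$ is trivial, take $R_i=Pg_P^-$.)

By dimension, there is $i\leq m^2$ with $U_i=U_{i+1}$. Call this group $U$. The pattern $g_PR_ig_P^-$ is inner and has size at most $s_{i+1}$, so $g_PUg_P^{-1}\subseteq U$, with equality by dimension. Since $Pg_P^-$ is inner, $[P]\cap H\subseteq Ug_P$. It follows that $U$ is normal in $G$ and that the images of words are dense in the linear algebraic group $G'=G/U$. Moreover, every word $g$ of length at most $\kappa$ has order at most $N$ in $G'$, because for some $\nu\leq N$ the pump $(g^\nu)^+$ is an inner pattern of size at most $s_0$.

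\emph{Step 2: $(G')^\circ$ is abelian.}
Let $\rho$ be the adjoint representation of $G'$, which has dimension at most $m^2$. Let $\Phi$ be the product of the first $N$ cyclotomic polynomials, which has degree at most $N^2$. Then $\Phi(\rho(g))=0$ for every word $g$ of length at most $\kappa$. By Lemma~\ref{lem:witness}, applied to the matrices $\rho(g_P)$ and to each entry of $\Phi(X)$, this holds for all words, and hence on all of $G'$. As $\Phi$ divides $X^{N!}-1$, the connected group $\rho((G')^\circ)$ has finite exponent and is trivial. So $(G')^\circ$ is abelian.

\emph{Step 3: $(G')^\circ$ is trivial.}
Let $\Gamma\leq G'$ be the abstract group generated by the images of the $g_P$. Then $\Gamma_0=\Gamma\cap(G')^\circ$ is dense in $(G')^\circ$ and is normal of index at most $J$ in $\Gamma$. Every coset of $\Gamma_0$ is represented by a possibly empty product of fewer than $J$ of the $g_P$. By Schreier's lemma, $\Gamma_0$ is generated by elements $tg_Pu^{-1}$ with $t,u$ such representatives. If $u'$ represents the coset of $u^{-1}$, then $tg_Pu^{-1}=(tg_Pu')(uu')^{-1}$, and both $tg_Pu'$ and $uu'$ lie in $\Gamma_0$. So $\Gamma_0$ is generated by words of length at most $2J\leq\kappa$. Being abelian, it has exponent dividing $N!$. The same then holds for $(G')^\circ$, which is therefore trivial.

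Thus $G$ is the union of $U$ and the cosets $gU\subseteq[gR_i]$, for words $g$ of length less than $J$. We may take $\gamma_1=J\mu+2m^2(m^2+1)^{m^2}N\kappa\mu$.
\end{proof}

Next we consider products in which the rank does not drop.

\begin{lemma}\label{lem:rank}
There is a small $\gamma_2$ with the following property. Let $\mathcal B$ be a set of admissible patterns of size at most $\ell$, let $\Sigma$ be the set of values of their instances, and suppose that all elements of $\Sigma$ have rank at most $r$. Then every matrix of rank $r$ in the semigroup $\langle\Sigma\rangle$ is $\gamma_2\ell$-covered.
\end{lemma}
\begin{proof}
The case $r=0$ is trivial, so let $r\geq1$. Call a context \emph{short} if it has size at most $\mu^2\ell$ and is an instance of a product of at most $\mu$ members of $\mathcal B$. By the two parts of Lemma~\ref{lem:witness}, a polynomial of degree at most $3m$ that does not vanish on $\langle\Sigma\rangle$ is nonzero at a short context.

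\emph{Step 1: a group.}
Let $x$ be a short stable context of rank $r$. Let $\mathcal P$ consist of the patterns $xBx$ such that $B$ is a product of at most $2\mu+2$ members of $\mathcal B$ and $[xBx]$ meets $H(x)$. This set is nonempty, since $x^3\in H(x)$. Let $G_x$ be the group given by Lemma~\ref{lem:group}. It is $\gamma_1(2\mu^2+2\mu+2)\ell$-covered. We claim that
\begin{equation}\label{eq:sandwich}
xtx\in G_x\qquad\text{whenever }t\in\langle\Sigma\rangle\text{ and }\rk xtx=r.
\end{equation}
We use induction on the number $k$ of factors of $t$. The case $k\leq2\mu+2$ holds by definition. Otherwise write $t=t'bt''$, where $t'$ has $\mu+1$ factors and $b\in\Sigma$. As $xt'b$ and $bt''x$ have rank $r$, there are short $u,v$ such that $xub$ and $bvx$ have rank $r$. By (R1) we have $xubvx\in H(x)$, and (R3) gives $b=bvx\,(xubvx)^{-1}xub$. Hence
\[ xtx=(x\,t'bv\,x)\,(x\,ubv\,x)^{-1}\,(x\,ubt''\,x). \]
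The three bracketed matrices have rank $r$, and each of $t'bv$, $ubv$ and $ubt''$ has fewer than $k$ factors. This proves~\eqref{eq:sandwich}.

\emph{Step 2: stable products.}
Let $z=b_1\cdots b_k$, with $b_i\in\Sigma$, be stable of rank $r$. If $k\leq2$ then $z$ is $2\ell$-covered, so let $k\geq3$. The product of suitable $r\times r$ minors of $zXz$ and of $X^2$ is nonzero at $X=z$, and hence at some short $x$. This $x$ is stable of rank $r$, and $\rk xzx=r$ by (R1). There is also a short $u$ such that $y=b_1ub_k$ has rank $r$. Then $y\in H(z)$, so $g=xyx$ has rank $r$ too. By~\eqref{eq:sandwich}, both $g$ and $xzx$ lie in $G_x$.

By (R3) we have $y=yxg^{-1}xy$. Since $z$ has the same image and kernel as $y$, it follows that $z=(yxg^{-1}x)z=z(xg^{-1}xy)$. Therefore
\[ z=yx\cdot g^{-1}(xzx)g^{-1}\cdot xy\ \in\ yx\,G_x\,xy. \]
So $z$ is $\gamma'\ell$-covered, where $\gamma'=\gamma_1(2\mu^2+2\mu+2)+4\mu^2+4$.

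\emph{Step 3: arbitrary products.}
Let $b_1\cdots b_k$ have rank $r$. Cut it from left to right into factors $z_1,\ldots,z_h$, each time taking the longest stable factor that starts at the current position, or a single $b_i$ if there is none. For $s>t$ we have $\rk z_sz_t<r$, as otherwise $z_t\cdots z_s$ would be stable by (R2). Lemma~\ref{lem:triangle}, with $a_s=z_{2s-1}$ and $c_s=z_{2s}$, gives $h\leq2\mu+1$. We may take $\gamma_2=(2\mu+1)\gamma'$.
\end{proof}

A matrix of low rank may be covered only by patterns whose general element has higher rank. For this reason the induction below factorises patterns rather than individual products.

\begin{proposition}\label{prop:star}
There is a small $\gamma_3$ such that, for every $\ell\geq1$, every product of elements of $W_\ell$ lies in $W_{\gamma_3\ell}$.
\end{proposition}
\begin{proof}
Let $\Omega=\cl{\langle W_\ell\rangle}$ and $\ell_r=(2\gamma_2+1)^{m+1-r}\ell$. We show, for $r=m+1,m,\ldots,0$, that the matrices of rank at least $r$ in $\Omega$ are $\ell_r$-covered. The case $r=m+1$ is vacuous, and the case $r=0$ gives the proposition.

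Assume the claim for $r+1$. Having rank at least $r$ is an open condition, so it suffices to cover each $w\in\langle W_\ell\rangle$ of rank at least $r$. Choose admissible patterns $P_1,\ldots,P_k$ of size at most $\ell_{r+1}$ with $w\in[P_1\cdots P_k]$ and $k$ minimal. We may assume $k\geq2$.

Suppose that some $[P_iP_{i+1}]$ contains a matrix of rank greater than $r$. Such matrices are then dense in this irreducible set, which by induction lies in $[P]$ for one admissible $P$ of size at most $\ell_{r+1}$. This contradicts the minimality of $k$. So Lemma~\ref{lem:rank} applies to $\mathcal B=\{P_1P_2,P_3P_4,\ldots\}$.

An instance of $P_1\cdots P_k$ of rank at least $r$ is a matrix of rank $r$ in $\langle\Sigma\rangle$, multiplied by an instance of $P_k$ if $k$ is odd. It is therefore $\ell_r$-covered. Since $\rk w\geq r$, these instances are dense in $[P_1\cdots P_k]$, so $w$ is $\ell_r$-covered.
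\end{proof}

Without bilinear operations, the value of a term is a product of elements of $W_1$ applied to a constant. The second assertion of Theorem~\ref{thm:pumping} therefore holds for any $\gamma\geq\gamma_3+1$.

\section{Reducing Recursion to Iteration}\label{sec:recursion}

Call a triple $(a,b,c)$ of matrices \emph{rigid} if $a$, $c$ and $abc$ are stable and have the same rank. We show that every long product contains a rigid triple, and that the middle of a rigid triple can eventually be simulated. The first statement is akin to the factorisation forests of~\cite{ANSW26}. Put $\omega=(\mu+1)(\mu+3)$ and $L=\omega^{m+1}$, which are small.

\begin{lemma}\label{lem:ramsey}
Every sequence of $L$ matrices has three adjacent nonempty segments whose products form a rigid triple.
\end{lemma}
\begin{proof}
Cut the sequence into $\omega$ equal segments. If the product of one of them has greater rank than the whole product, pass to that segment and repeat. This can happen at most $m$ times. We thus find adjacent segments whose products $b_1,\ldots,b_\omega$ all have the same rank $r$ as $b_1\cdots b_\omega$. If $r=0$ then $(b_1,b_2,b_3)$ is rigid, so let $r\geq1$.

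Any $\mu+2$ consecutive $b_i$ contain a stable factor. Otherwise (R2) gives $\rk b_jb_i<r$ for all $j\geq i$ in this range, and $a_s=b_s$, $c_s=b_{s+1}$ contradict Lemma~\ref{lem:triangle}. Hence there are stable factors $z_1,\ldots,z_{\mu+1}$, in this order, separated by nonempty gaps. By Lemma~\ref{lem:triangle} with $a_s=c_s=z_s$, there are $s>t$ with $\rk z_sz_t=r$. Take $a=z_t$ and $c=z_s$, and let $b$ be the product between them. Then $abc$ is stable by (R2).
\end{proof}

An increasing chain of closed matrix monoids need not stabilise, as observed in~\cite{ANSW26}. Chains of groups generated over $K$ do stabilise~\cite{NPSSW22}, and this is enough for rigid triples.

\begin{lemma}\label{lem:chain}
There is a small $\gamma_4$ such that every chain $\cS_0\subseteq\cS_1\subseteq\cdots$ of submonoids of $K^{m\times m}$ has an index $j\leq\gamma_4$ with the following property: for every rigid triple $(a,b,c)$ of elements of $\cS_{j+1}$, we have $abc\in\cl{a\,\cS_j\,c}$.
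\end{lemma}
\begin{proof}
For $1\leq r\leq m$ choose sets $F^r_0\subseteq F^r_1\subseteq\cdots$ such that $F^r_j$ consists of stable matrices of rank $r$ in $\cS_j$, and every polynomial of degree at most $m$ that vanishes on $F_j^r$ vanishes on all such matrices. We add a matrix only when it shrinks the space of vanishing polynomials, so $|F^r_j|\leq\mu$.

For $x\in F^r_j$, the set $x\cS_jx\cap H(x)$ is a nonempty semigroup of matrices over $K$. Its closure $G_j(x)$ in $H(x)$ is a group with at most $J$ components, by Lemma~\ref{lem:components}. Whenever $G_j(x)$ grows with $j$, it gains either in dimension or in number of components, so it grows at most $(m^2+1)J$ times. Hence there is $j\leq\gamma_4:=m\mu(1+(m^2+1)J)$ such that, for all $r$, we have $F^r_{j+1}=F^r_j$ and $G_{j+1}(x)=G_j(x)$ for all $x\in F^r_j$.

Let $(a,b,c)$ be a rigid triple in $\cS_{j+1}$, and put $z=abc$ and $r=\rk z$. We may assume $r\geq1$. Since $a$ and $c$ are stable, $azc=a^2bc^2$ has rank $r$. As $z\in\cS_{j+1}$ is stable of rank $r$, there is $x\in F^r_{j+1}=F^r_j$ such that $u=axc$ has rank $r$. Thus $u\in H(z)$.

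The set $\Gamma=a\cS_{j+1}c\cap H(z)$ is a semigroup containing $z$ and $u$. Its closure in $H(z)$ is a group, so it contains $u^{-1}zu^{-1}$, and hence $z\in\cl{u\Gamma u}$. For $asc\in\Gamma$ with $s\in\cS_{j+1}$ we have
\[ u\,(asc)\,u=a\,(x\,casca\,x)\,c. \]
This matrix has rank $r$, so $x\,casca\,x\in G_{j+1}(x)=G_j(x)\subseteq\cl{\cS_j}$. Therefore $u\Gamma u\subseteq\cl{a\cS_jc}$, and so $z\in\cl{a\cS_jc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pumping}]
For a monoid $\cS\subseteq\M$, an \emph{$\cS$-term} is a term in which every node is decorated with a matrix of $\cS$, to be applied to the output of that node. Its \emph{height} is the largest number of nodes on a branch. Define monoids $\cS_j$ and sets $Y_j\subseteq\C^m$ as follows:
\begin{itemize}
\item $\cS_0=\{I\}$;
\item $Y_j$ is the set of values of $\cS_j$-terms of height at most $L$;
\item $\cS_{j+1}$ is generated by $\cS_j$, the linear operations, and the maps $f(y,\cdot)$ and $f(\cdot,y)$ for all bilinear operations $f$ and all $y\in Y_j$.
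\end{itemize}
By induction, $\cS_j$ consists of values of contexts and $Y_j$ of values of terms. Fix $j\leq\gamma_4$ as in Lemma~\ref{lem:chain}.

We claim that every $\cS_j$-term of height at most $L+1$ has its value in $\cl{Y_j}$. We use induction on its number of nodes, and may assume that it has a branch with $L+1$ nodes. The subterms hanging off this branch have height at most $L$. So the value is $M_1\cdots M_Lw$, where $M_i\in\cS_{j+1}$ is the action of the $i$th node of the branch with its decoration, and $w$ is the value of the decorated leaf. By Lemma~\ref{lem:ramsey} this product has the form $M'abcM''w$ with $(a,b,c)$ rigid. By the choice of $j$ it lies in the closure of
\[ \{M'ascM''w:s\in\cS_j\}. \]
Each of these vectors is the value of an $\cS_j$-term of height at most $L+1$ with fewer nodes: delete the nodes forming $b$ and the subterms hanging off them, and multiply the decoration of the first node of $c$ on the left by $s$. The claim follows.

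By the claim, every operation maps arguments in $Y_j$ into $\cl{Y_j}$. By continuity $\cl{Y_j}$ is closed under all operations, so it is the closure of the set of values of all terms.

It remains to bound sizes. Let $\ell_i=(2^{L+1}\gamma_3)^i$. We have $\cS_0\subseteq W_{\ell_0}$. Suppose that $\cS_i\subseteq W_{\ell_i}$. An $\cS_i$-term of height at most $L$ has fewer than $2^L$ nodes, so each element of $Y_i$ lies in $[P]$ for a term pattern $P$ of size less than $2^{L+1}\ell_i$. The generators of $\cS_{i+1}$ thus lie in $W_{2^{L+1}\ell_i}$, and Proposition~\ref{prop:star} gives $\cS_{i+1}\subseteq W_{\ell_{i+1}}$. Hence $\cl{Y_j}$ is the union of the sets $[P]$ with $|P|\leq(2^{L+1}\gamma_3)^{\gamma_4+1}$. The logarithm of this bound is small.
\end{proof}

\section{Reducing Hybrid Automata to Multilinear Systems}\label{sec:algorithm}

We first show how to compute with a single pattern. Let $\sigma$ be the bit size of the multilinear system, with $K$ given by the minimal polynomial of a primitive element and everything written densely. Thus $m,\delta\leq\sigma$, and the value of a term or context of size $s$ has bit size $(\sigma s)^{O(1)}$. A set of instances of $P$ is \emph{$\Delta$-dense} if every polynomial of degree at most $\Delta$ that vanishes at their values vanishes on $[P]$.

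\begin{proposition}\label{prop:pattern}
Let $P$ be a term pattern. Then $\deg[P]\leq(\sigma|P|)^{\poly(m)}$, and a $\Delta$-dense set of instances can be computed in time $(\sigma|P|\Delta)^{\poly(m)}$. In time $(\sigma|P|)^{\poly(m)}$ one can check that a given expression $P$ is a pattern and compute equations over $K$ for $[P]$.
\end{proposition}
\begin{proof}
Let $v$ be a stable context of size at most $|P|$. Its eigenvalues have logarithmic height $(\sigma|P|)^{O(1)}$ and lie in a field of degree at most $m!\,\sigma$. By Masser's bound, their relation lattice $\Lambda$ has a basis with entries at most $\beta=(\sigma|P|)^{\poly(m)}$. So we can compute $\Lambda$ by exhaustive search, and decide whether $v$ is pumpable, within the stated time. If it is, the closure of the set of $z$ in~\eqref{eq:cyclic} is a component of the zero set of at most $m$ binomials of degree at most $m\beta$. By (D1) and (D2), $\deg[v^+]\leq(m\beta)^mm^{m^2}$.

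Now $[P]$ is the closure of the image of a multilinear map on $[v_1^+]\times\cdots\times[v_k^+]$, with one factor for each occurrence of a pump. At a general point, the differential of this map has rank $\dim[P]\leq m$. The tangent spaces of at most $m$ factors already achieve this rank. Fixing the other factors at their values at this point therefore leaves the closure of the image unchanged. By (D1) and (D2), $\deg[P]\leq m^m\big((m\beta)^mm^{m^2}\big)^m$.

Let $\eta=\binom{m^2+\Delta}{\Delta}$. We compute $\Delta$-dense sets for the subpatterns of $P$ from the leaves up. At an operation, we apply it to all tuples of instances chosen for its arguments, which suffices by multilinearity. At a pump $v^+$, we apply $v,v^2,\ldots,v^\eta$ to the instances chosen for its argument, which suffices by Lemma~\ref{lem:witness}. After each step we keep at most $\eta$ instances, selected by Gaussian elimination. All instances have size at most $\eta|P|$, which gives the time bound. When $\Delta$ is the above bound on $\deg[P]$, linear algebra and (D3) yield equations for $[P]$.
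\end{proof}

We remove the continuous dynamics with the discretisation of~\cite[Sec.~7]{MOPW20}. We repeat the argument, since we need to bound its cost.

\begin{lemma}\label{lem:discrete}
In time $2^{\poly(n)}$ one can compute a number field $K$ containing all matrix entries of the automaton, and matrices $B_q\in K^{d\times d}$ such that $\cl{\{B_q^j:j\geq0\}}=\cl{\{e^{A_qt}:t\geq0\}}$ for all $q\in Q$.
\end{lemma}
\begin{proof}
Let $K$ be generated by the matrix entries and the eigenvalues of the $A_q$. These are $\poly(n)$ numbers of logarithmic height $\poly(n)$, each of degree at most $n$ over the field generated by its predecessors. So $K$ has degree $2^{\poly(n)}$, and standard algorithms~\cite{Lenstra92} construct it in time $2^{\poly(n)}$.

Write $A_q=\sum_{i=1}^k\alpha_iE_i+A_0$, with distinct eigenvalues $\alpha_i$, spectral projections $E_i$ and nilpotent part $A_0$. Renumber so that $\alpha_1,\ldots,\alpha_s$ is a basis of the $\Q$-span of the eigenvalues. There are embeddings $\iota_1,\ldots,\iota_s$ of $K$ with $\det(\iota_l\alpha_j)_{l,j\leq s}\neq0$. By Cramer's rule, the rational coordinates of each $\alpha_i$ in this basis have logarithmic height $\poly(n)$. Multiplying them all by a common denominator gives integers $c_{ij}$ of absolute value at most $2^{\poly(n)}$. With $p_j$ the $j$th prime, put
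\[ \lambda_i=\prod_{j\leq s}p_j^{c_{ij}},\qquad B_q=\Big(\sum_i\lambda_iE_i\Big)e^{A_0}. \]
For $a\in\Z^k$ we have $\lambda^a=1$ if and only if $a\cdot\alpha=0$.

Given a polynomial $f$, expand $f\big((\sum_iz_iE_i)e^{tA_0}\big)=\sum_af_a(t)z^a$ with polynomials $f_a$. Then $f(e^{A_qt})=\sum_af_a(t)e^{(a\cdot\alpha)t}$ and $f(B_q^j)=\sum_af_a(j)(\lambda^a)^j$. Group the exponents $a$ by the value of $a\cdot\alpha$, or equivalently of $\lambda^a$. Each of the two exponential polynomials vanishes identically exactly when the $f_a$ sum to zero in every group.
\end{proof}

The initial sets are real varieties, and we need their complex closures. These were studied by Roy and Vorobjov~\cite{RV02}; Appendix~\ref{app:initial} proves the form that we use. We identify $\C^d$ with $\R^{2d}$.

\begin{lemma}\label{lem:initial}
Each $\cl{T_q}$ has degree at most $2^{\poly(n)}$, and a quantifier-free formula defining it can be computed in time $2^{\poly(n)}$.
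\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the upper bounds in Theorem~\ref{thm:separation}]
By continuity, the closures of the sets $\mathcal M_{o,q}$ and $\mathcal R_{o,q}$ form the least solution of~\eqref{eq:rules} in closed sets. If $X$ is closed then $\{M:MX\subseteq X\}$ is a closed monoid. So by Lemma~\ref{lem:discrete} these closures do not change when we replace the second rule by $\mathcal X_{o,q}\supseteq B_q\mathcal X_{o,q}$.

We encode the resulting rules as a multilinear system. Let $\C^m$ be the direct sum of one block $\C\oplus\C^{d\times d}$ for each of the $2|Q|^2$ sets. A member $Z$ of a set is encoded by the vector that is $(1,Z)$ in the corresponding block and zero elsewhere. The first rule gives constants. Every other rule gives an operation that reads the blocks named on its right-hand side and writes to the block named on its left. Multiplication by a fixed matrix $B$ becomes $(h,Z)\mapsto(h,BZ)$, and the fourth rule becomes the bilinear map
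\[ \big((h,Z),(h',Z')\big)\longmapsto\big(hh',\,(hB+CZD)Z'\big). \]
The nonzero values of terms are exactly the encodings of the members of the least solution. We have $m=\poly(n)$ and $\sigma,\delta\leq2^{\poly(n)}$, and bilinear operations arise only from call edges.

By Theorem~\ref{thm:pumping} it suffices to consider term patterns of size at most $\ell$, where $\ell=2^{\poly(n)}$ without recursion and $\ell=2^{2^{\poly(n)}}$ in general. We may assume $\ell\geq2^n$. By irreducibility, each $[P]$ is either $\{0\}$ or the encoding of a variety $Z_P\subseteq\C^{d\times d}$ in a single block. Hence
\begin{equation}\label{eq:union}
\cl{S_q}=\bigcup_{o,P}X_{o,P},\qquad X_{o,P}=\cl{Z_P\cdot\cl{T_o}},
\end{equation}
where $o\in Q$ and $P$ ranges over the patterns of size at most $\ell$ that belong to the block of $\mathcal R_{o,q}$. There are $\sigma^{O(\ell)}$ such pairs.

By Proposition~\ref{prop:pattern}, Lemma~\ref{lem:initial}, (D1) and (D2), each $X_{o,P}$ has degree at most $\Delta=\ell^{\poly(n)}$. This gives the degree bounds. The set $Z_P\cdot\cl{T_o}$ is constructible, so $X_{o,P}$ is also its Euclidean closure. It is thus defined by the formula
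\[ \forall\varepsilon>0\ \ \exists Z\in Z_P\ \ \exists x\in\cl{T_o}:\quad\|y-Zx\|^2<\varepsilon, \]
in which two more real variables describe the primitive element of $K$. This formula has $\poly(n)$ variables. We can compute it and eliminate its quantifiers in time $\ell^{\poly(n)}$.

To certify that $V_q$ meets $\mathit{Bad}$, guess $o$ and $P$, check that they occur in~\eqref{eq:union}, and decide whether $X_{o,P}$ meets $\mathit{Bad}$. This takes nondeterministic time $\ell^{\poly(n)}$, which proves the upper bounds in Theorem~\ref{thm:separation}.

Finally, by (D3) and summing squares, $X_{o,P}\cap\R^d$ is the zero set of one real polynomial $f$ of degree at most $2\Delta$. The condition $\forall y\in\R^d\,(f(y)=0\leftrightarrow y\in X_{o,P})$ is a formula in the $\ell^{\poly(n)}$ unknown coefficients of $f$, so we can find such an $f$ in time $2^{\ell^{\poly(n)}}$. Doing this for every pair in~\eqref{eq:union} computes $V_q$ in time $2^{\ell^{\poly(n)}}$, as required.
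\end{proof}

\begin{corollary}\label{cor:languages}
Given a language $\mathcal L\subseteq\Sigma^*$ and a morphism $\phi$ from $\Sigma^*$ to square matrices with algebraic entries, one can compute a system of equations for $\cl{\phi(\mathcal L)}$
\begin{itemize}
\item[(a)] in triply exponential time, if $\mathcal L$ is given by a context-free grammar;
\item[(b)] in doubly exponential time, if $\mathcal L$ is given by a finite automaton;
\item[(c)] in exponential time, if $\mathcal L=\Sigma^*$ and the matrices are invertible.
\end{itemize}
\end{corollary}
\begin{proof}
Use the above encoding with one block for each nonterminal of a grammar in Chomsky normal form, or for each state of the automaton. The latter needs no bilinear operations. Then $\cl{\phi(\mathcal L)}$ is a union of $\sigma^{O(\ell)}$ varieties $Z_P$ of degree $\ell^{\poly(n)}$. For (a) and (b), let $\Delta$ be the resulting bound on its degree, compute a $\Delta$-dense set for each $P$, and use linear algebra and (D3).

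In case (c) there are at most $J$ irreducible components by Lemma~\ref{lem:components}, and each is one of the $Z_P$. So the degree is at most $\Delta=2^{\poly(n)}$. It remains to compute the chain in the proof of Lemma~\ref{lem:witness} for this $\Delta$, representing each space $I_k$ by a minimal set of products of length at most $k$ that determines it.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Both lower bounds use the automata of Section~\ref{sec:counter}. These have no continuous dynamics and one initial state, and their size is polynomial in $k$ and in the size of $(\mathcal U,z_0)$.

\begin{theorem}\label{thm:size}
For every $k$ there is an affine program of size $\poly(k)$ with a location $q$ such that every Boolean combination of polynomial equations defining $V_q$ contains at least $2^{2^k-1}$ monomials, and every system of equations defining $V_q$ has degree at least $2^{2^k-1}$. For recursive affine programs the same holds with the bound $2^{2^{2^k-1}}$.
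\end{theorem}
\begin{proof}
Take $\mathcal A_k$ or $\mathcal A_k'$, with $\mathcal U=\{z\mapsto2z-1,\ z\mapsto2z\}$ and $z_0=1$. Restrict a description of $V_q$ to the line on which the counter is final, the constant variable is $1$, and $z$ varies. The restriction defines $\{1,\ldots,2^\tau\}$. Each of these points must be a root of one of the polynomials that do not vanish on the whole line, as otherwise the description would hold at almost every point of the line. By Descartes' rule of signs, these polynomials have at least $2^\tau$ monomials in total. In a system of equations, one of them has all $2^\tau$ points as roots.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:separation}]
Fix a nondeterministic Turing machine running in exponential, respectively doubly exponential, time, and let $w$ be an input. The standard reduction to the modified Post correspondence problem~\cite[Sec.~8.5]{HU79} produces in polynomial time pairs of words $(u_0,v_0),\ldots,(u_s,v_s)$ with the following properties. The machine accepts $w$ if and only if $u_0u_{i_1}\cdots u_{i_h}=v_0v_{i_1}\cdots v_{i_h}$ for some sequence of indices. If it accepts in $t$ steps, then there is such a sequence with $h=O((t+|w|)^2)$. Take $\mathcal A_k$, respectively $\mathcal A'_k$, with $k=\poly(|w|)$ so large that $\tau$ exceeds this bound.

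Regard the letters as distinct nonzero digits in some base $b$, and let $\#u$ be the number represented by a word $u$. Start from $z_0=(\#u_0,\#v_0)$, and let $\mathcal U$ consist of the identity and the maps
\[ (z_1,z_2)\longmapsto\big(b^{|u_i|}z_1+\#u_i,\ b^{|v_i|}z_2+\#v_i\big). \]
Add an edge from $q$ to a new location $q'$, with the update $(z_1,z_2):=(z_1-z_2,0)$. As in Section~\ref{sec:counter}, the fibre of $V_{q'}$ over the final counter value is the image of the finite set $\mathcal U^\tau(z_0)$ under this update. So $V_{q'}$ contains the state with final counter value, constant variable $1$ and $z=(0,0)$ if and only if the machine accepts $w$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGLSW26}
R.~Ait El Manssour, R.~Guttenberg, N.~Lhote, M.~Shirmohammadi and J.~Worrell.
Revisiting finiteness of matrix monoids. In \emph{ICALP}, 2026. arXiv:2611.26143.

\bibitem{AKSV25}
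R.~Ait El Manssour, G.~Kenison, M.~Shirmohammadi and A.~Varonka.
Simple linear loops: algebraic invariants and applications. In \emph{POPL}, 2025. arXiv:2407.09154.

\bibitem{ANSW26}
R.~Ait El Manssour, M.~Naraghi, M.~Shirmohammadi and J.~Worrell.
Algebraic closure of matrix sets recognized by 1-VASS. In \emph{SODA}, 2026. arXiv:2507.09373.

\bibitem{BPR06}
S.~Basu, R.~Pollack and M.-F.~Roy.
\emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.

\bibitem{BS64}
A.~Borel and J.-P.~Serre.
Th\'eor\`emes de finitude en cohomologie galoisienne. \emph{Comment. Math. Helv.} 39, 1964.

\bibitem{BHKST20}
G.~Bumpus, C.~Haase, S.~Kiefer, P.-I.~Stoienescu and J.~Tanner.
On the size of finite rational matrix semigroups. In \emph{ICALP}, 2020.

\bibitem{CR62}
C.~W.~Curtis and I.~Reiner.
\emph{Representation Theory of Finite Groups and Associative Algebras}. Interscience, 1962.

\bibitem{DJK05}
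H.~Derksen, E.~Jeandel and P.~Koiran.
Quantum automata and algebraic groups. \emph{J. Symbolic Comput.} 39, 2005.

\bibitem{EKL10}
J.~Esparza, S.~Kiefer and M.~Luttenberger.
Newtonian program analysis. \emph{J. ACM} 57(6), 2010.

\bibitem{GLSW26}
R.~Guttenberg, N.~Lhote, M.~Shirmohammadi and J.~Worrell.
Burnside problems for matrix semigroup quotients with applications to border complexity. arXiv:2611.26102, 2026.

\bibitem{Heintz83}
J.~Heintz.
Definability and fast quantifier elimination in algebraically closed fields. \emph{Theoret. Comput. Sci.} 24, 1983.

\bibitem{HU79}
J.~E.~Hopcroft and J.~D.~Ullman.
\emph{Introduction to Automata Theory, Languages, and Computation}. Addison-Wesley, 1979.

\bibitem{HOPW23}
E.~Hrushovski, J.~Ouaknine, A.~Pouly and J.~Worrell.
On strongest algebraic program invariants. \emph{J. ACM} 70(5), 2023. Preliminary version in \emph{LICS}, 2018.

\bibitem{Humphreys}
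J.~E.~Humphreys.
\emph{Linear Algebraic Groups}. Springer, 1975.

\bibitem{Lenstra92}
H.~W.~Lenstra, Jr.
Algorithms in algebraic number theory. \emph{Bull. Amer. Math. Soc.} 26, 1992.

\bibitem{MOPW20}
R.~Majumdar, J.~Ouaknine, A.~Pouly and J.~Worrell.
Algebraic invariants for linear hybrid automata. In \emph{CONCUR}, 2020. Section numbers refer to arXiv:1902.10452.

\bibitem{Masser88}
D.~W.~Masser.
Linear relations on algebraic groups. In \emph{New Advances in Transcendence Theory}. Cambridge University Press, 1988.

\bibitem{MPS06}
M.~M\"uller-Olm, M.~Petter and H.~Seidl.
Interprocedurally analyzing polynomial identities. In \emph{STACS}, 2006.

\bibitem{MS04}
M.~M\"uller-Olm and H.~Seidl.
Precise interprocedural analysis through linear algebra. In \emph{POPL}, 2004.

\bibitem{NPSSW22}
K.~Nosan, A.~Pouly, S.~Schmitz, M.~Shirmohammadi and J.~Worrell.
On the computation of the Zariski closure of finitely generated groups of matrices. In \emph{ISSAC}, 2022. Corrected version: arXiv:2106.01853.

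\bibitem{RT05}
E.~Rodr\'iguez-Carbonell and A.~Tiwari.
Generating polynomial invariants for hybrid systems. In \emph{HSCC}, 2005.

\bibitem{RV02}
M.-F.~Roy and N.~Vorobjov.
The complexification and degree of a semi-algebraic set. \emph{Math. Z.} 239, 2002.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:initial}}\label{app:initial}

Write $T=T_q$. Using one quantified variable for each algebraic coefficient, we define $T$ by a formula with integer coefficients. Every formula below has $\poly(n)$ variables, boundedly many alternations and length $2^{\poly(n)}$. Each step thus takes time $2^{\poly(n)}$, by the results recalled in Section~\ref{sec:background}.

For $I\subseteq\{1,\ldots,d\}$ let $\pi_I$ be the projection onto the coordinates $x_I$. Let $T^I$ be the set of points of $T$ that are isolated, in the Euclidean topology, in their fibre of $\pi_I|_T$. This set is semialgebraic and $\pi_I$ has finite fibres on it, so its dimension is at most $|I|$. For $j\notin I$, its projection onto the coordinates $(x_I,x_j)$ therefore has empty interior. So this projection lies in the zero set of the product of the nonzero polynomials in a quantifier-free formula for it. Let $f_j(x_I,x_j)$ be the squarefree part of that product, and put
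\[ X^I=\{x\in\C^d:\ f_j(x)=0\text{ and }(\partial f_j/\partial x_j)(x)\neq0\text{ for all }j\notin I\}. \]
If nonempty, $X^I$ is smooth of pure dimension $|I|$, so its irreducible components are its Euclidean connected components, which we can compute. Their closures are components of the common zero set of the $f_j$, and so have total degree at most $2^{\poly(n)}$ by (D1).

Call a component $C$ of $X^I$ \emph{good} if $\pi_I(C\cap T)$ has nonempty Euclidean interior in $\R^I$. This is a first-order condition. We claim that $\cl T$ is the union of the closures of the good components, over all $I$. The lemma follows, since the Zariski and Euclidean closures of a component agree.

If $C$ is good, then $C\cap T$ is dense in $C$ by dimension, so $\cl C\subseteq\cl T$. Conversely, let $Z$ be an irreducible component of $\cl T$, and choose $I$ with $|I|=\dim Z$ such that $\pi_I$ is dominant on $Z$. As the $f_j$ are squarefree, there is a nonzero polynomial $h(x_I)$ that vanishes wherever some $f_j$ and $\partial f_j/\partial x_j$ vanish together. The set $T\cap Z$ is dense in $Z$. So $Z$ is defined over $\R$, and there is a point $p\in T\cap Z$ at which $\cl T$ is smooth, $\pi_I|_Z$ is a local isomorphism and $h\neq0$. Since $T=\cl T\cap\R^d$, near $p$ the set $T$ is the graph of an analytic map on an open ball of $\R^I$ on which $h\neq0$. This graph lies in $T^I$, hence in $X^I$. Being connected, it lies in one component $C$, which is good. The graph is dense in $Z$, so $Z\subseteq\cl C$. \qed

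\end{document}
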